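\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\para}[1]{\paragraph*{#1}}

\title{Diameter in Planar Graphs in Almost-Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A line of work based on Voronoi diagrams has brought the time for computing the diameter of a planar graph down to $\tilde O(n^{3/2})$ [Zheng and Prigan, 2026]. Abboud, Mozes and Weimann [ESA'23] asked whether $n^{1+o(1)}$ time is possible. We show that it is, even for directed planar graphs with real lengths.
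\begin{itemize}
\item For static graphs, we give a Las Vegas algorithm that computes the exact diameter, radius and all eccentricities in $n^{1+o(1)}$ expected time. More generally, given any set of additively weighted sites, it finds the farthest site of every vertex.
\item For dynamic graphs, this yields $n^{1+o(1)}$ time per update, which matches the known conditional lower bound. It also yields an $n^{2+o(1)}$ time algorithm for replacement diameter.
\end{itemize}
The algorithm is a reduction to exact distance oracles, and we use the oracle of Mozes and Prigan as a black box. The reduction uses no separators. It applies random sampling to the \emph{farthest-site} Voronoi diagram of the entire graph.
\end{abstract}

\section{Introduction}

The \emph{eccentricity} of a vertex is the maximum distance from it to another vertex. The largest eccentricity in a graph is its \emph{diameter}, and the smallest is its \emph{radius}. In general sparse graphs, the {\sc diameter} problem requires $n^{2-o(1)}$ time under the Orthogonal Vectors (OV) hypothesis~\cite{RV13}.

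Planar graphs escape this barrier. Cabello~\cite{Cabello} used Voronoi diagrams (VDs) to solve {\sc diameter} in weighted directed planar graphs in $\tilde O(n^{11/6})$ expected time, and Gawrychowski et al.~\cite{GKMSW} improved this to $\tilde O(n^{5/3})$. For unweighted undirected planar graphs with diameter $D$, Abboud, Mozes and Weimann~\cite{AMW} obtained the bounds $n^{3+o(1)}/D^2$ and $\tilde O(nD^2)$, and Fredslund-Hansen, Mozes and Weimann~\cite{FMW} obtained $\tilde O(n^{8/5})$ for every $D$. The current record, which holds for weighted directed graphs, is the $\tilde O(n^{3/2})$ algorithm of Zheng and Prigan~\cite{ZP}. Near-linear time is known for $(1+\eps)$-approximations, in undirected~\cite{WY,CS19} and recently in directed~\cite{AKMR} planar graphs.

The main question left open in~\cite{AMW} is whether the exact problem can be solved in $n^{1+o(1)}$ time, or whether it admits a super-linear lower bound. The exponent $3/2$ is a natural candidate for such a lower bound (see the discussion in~\cite{ZP}), since $n^{3/2}$ is the number of distances between the vertices and a single separator of size $\sqrt n$.

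\subsection{Static Planar Diameter}

We answer the question with an algorithm that is optimal up to a subpolynomial factor.

\begin{theorem}[Static Diameter]\label{thm:main}
There is a Las Vegas algorithm that, given an $n$-vertex directed planar graph with real lengths and no negative cycles, computes the diameter, the radius and all eccentricities in $n^{1+o(1)}$ expected time.
\end{theorem}

Theorem~\ref{thm:main} is obtained by applying the next theorem to the reversed graph, with every vertex being a site of weight zero. There is no restriction on the number of sites or on the number of faces they lie on.

\begin{theorem}[Farthest Sites]\label{thm:farthest}
Let $G$ be as in Theorem~\ref{thm:main}, and let $S$ be a nonempty set of vertices (\emph{sites}) with real weights $\omega(\cdot)$. There is a Las Vegas algorithm that computes, for every vertex $v$, the value $\max_{s\in S}\,(\omega(s)+d(s,v))$ and a site attaining it, in $n^{1+o(1)}$ expected total time.
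\end{theorem}

\para{From nearest sites to farthest sites.}
The algorithms of~\cite{Cabello,GKMSW,ZP} build nearest-site VDs separately for every source, with the sites lying on a separator. We treat all the sources together, as the sites of one farthest-site VD, and we divide the sites rather than the graph.

We take a small random sample $R$ of the sites and find, for every vertex $v$, its farthest site $u\in R$. The shortest path from $u$ to $v$ has an arc where $u$ becomes the farthest site of $R$. We call this arc the \emph{gate} of $v$. It lies on the bisector of $u$ and another site of $R$, and every site that is farther from $v$ than $u$ is in \emph{conflict} with it, in a sense that can be tested at its two endpoints. We prove two facts about conflicts. First, the gates on one bisector that conflict with a given site are consecutive, and they can be found by binary search. Second, in expectation, the average site has conflicts on only $O(1)$ bisectors. We can therefore cut the gates into blocks, each conflicting with a small fraction of the sites, and recurse on the blocks. The total number of sites grows by only a constant factor per level.

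All this requires fast access to distances and shortest paths between arbitrary vertices. For distances we use the oracle of Charalampopoulos et al.~\cite{JACM}, with the recent $n^{1+o(1)}$ time construction of Mozes and Prigan~\cite{MP}. We show that access to shortest paths follows in a black-box way.

\para{Related techniques.}
The scheme of sampling and conflict lists is that of Clarkson and Shor~\cite{CS}, who used it to compute the diameter of a point set in $\mathbb R^3$. Our blocks play the role of the cells in Matou\v{s}ek's shallow cuttings~\cite{Mat}. Farthest-site VDs were studied in the abstract setting by Mehlhorn, Meiser and Rasch~\cite{MMR}, and on polyhedral surfaces of genus zero by Aronov et al.~\cite{AKOV}. Our Lemma~\ref{lem:pairs} is a graph analogue of the fact that these diagrams have linearly many pairs of adjacent cells. Its proof, and the counting that follows it, adapt arguments that are known for pseudo-disks~\cite{BPR,ADEP}. When the sites lie on a few prescribed faces, binary searches for the place where a third site cuts a bisector appear in~\cite{GKMSW,BGMPW,MP}. Our Lemma~\ref{lem:interval} allows the three sites to be anywhere, and in return it only searches a given list of arcs.

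\medskip
Two questions remain open. One is whether the algorithm can be derandomized. The other is whether the $n^{o(1)}$ factor, which comes both from the oracle and from our recursion, can be made polylogarithmic.

\subsection{Dynamic Planar Diameter}

A reduction from OV in~\cite{AMW} rules out $O(n^{1-\eps})$ amortized time per weight change for maintaining the diameter of a planar graph, even if the weights only increase or only decrease. By Theorem~\ref{thm:main}, recomputing from scratch after every update meets this bound up to an $n^{o(1)}$ factor.

\begin{corollary}[Dynamic Diameter]
The diameter of a weighted directed planar graph can be maintained in $n^{1+o(1)}$ expected time per edge insertion, edge deletion or weight change, as long as the graph remains planar and has no negative cycles.
\end{corollary}

Similarly, we can apply Theorem~\ref{thm:main} once for each of the $O(n)$ edges.

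\begin{corollary}[Replacement Diameter]
For $G$ as in Theorem~\ref{thm:main}, the diameters of $G\setminus\{e\}$ for all edges $e$ can be computed in $n^{2+o(1)}$ expected time.
\end{corollary}

In particular, the $n^{7/3+o(1)}$ total time bounds of~\cite{AMW} for incremental and for replacement diameter both drop to $n^{2+o(1)}$, and the graph no longer has to be unweighted or undirected.

\section{Preliminaries}\label{sec:prelim}

We write $d(x,y)$ for the distance from $x$ to $y$. An \emph{arc} is directed and an \emph{edge} is undirected. Topological notions refer to a fixed plane embedding of the underlying undirected graph. The notation $\tilde O(\cdot)$ hides factors polylogarithmic in $n$, and we assume that $n$ exceeds a sufficiently large constant.

We rely on the following two theorems.

\begin{theorem}[{\cite[Theorem 1.1]{MP}}]\label{thm:oracle}
Given an $n$-vertex weighted directed planar graph with no negative cycles, one can construct in $n^{1+o(1)}$ time a data structure that reports the exact distance between any two vertices in $\log^{2+o(1)}n$ time.
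\end{theorem}

\begin{theorem}[Hanani--Tutte~\cite{Tutte}]\label{thm:ht}
A graph is planar if it has a drawing in the plane in which every two edges with no common endpoint cross an even number of times.
\end{theorem}

\para{Simplifying the input.}
Consider an instance of Theorem~\ref{thm:farthest}. We discard loops and keep only the shortest arc among parallel arcs. Let $\Lambda$ be the sum of the absolute values of all lengths and site weights. We add arcs of length $2\Lambda+1$, preserving planarity, so that the graph is connected and every edge consists of two opposite arcs. Finite values $\omega(s)+d(s,v)$ are at most $\Lambda$ and do not change, and infinite ones become larger than $\Lambda$. It therefore suffices to find the farthest sites in the new graph. The values are then obtained by one oracle query per vertex.

Next, we compute the distances $\phi(\cdot)$ from an arbitrary vertex in $\tilde O(n)$ time~\cite{MW}. We add $\phi(x)-\phi(y)$ to the length of every arc $xy$, which makes it nonnegative. We add $c-\phi(s)$ to every weight $\omega(s)$, with $c$ large enough to make all weights nonnegative. This shifts $\omega(s)+d(s,v)$ by $c-\phi(v)$, so the farthest sites of $v$ stay the same.

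Finally, we attach to every site $s$ a new leaf, by an edge of length $\omega(s)$ in both directions, and we make the leaf a site in place of $s$. The weights are no longer needed. From now on $G$ is the resulting graph and $n$ is its number of vertices, which has at most doubled. We identify the vertices with the numbers $1,\dots,n$.

\para{Breaking ties.}
We use the perturbation of Erickson, Fox and Lkhamsuren~\cite{EFL} with one additional term. Choose integers $a(xy)=-a(yx)$ that sum to $1$ counterclockwise around every bounded face. To find them, root a spanning tree of the dual graph at the outer face, set $a=0$ on the edges outside this tree, and determine the other values from the leaves up. Then $|a|=O(n)$, and the counterclockwise sum of $a$ along a simple cycle is the number of faces it encloses. Let $b(xy)=x$ if $x$ is a site, and $b(xy)=0$ otherwise. We add
\[
\eta+\eta^2a(xy)+\eta^3b(xy)
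\]
to the length of every arc $xy$, where $\eta>0$ is sufficiently small.

As usual, and as in~\cite{MP}, the perturbation is symbolic. A length is stored as its tuple of coefficients, and tuples are added coordinatewise and compared lexicographically. (For integer lengths, it suffices to append $O(\log n)$ low-order bits.) A farthest site after the perturbation is also a farthest site before it. From now on $d$ denotes the perturbed distance, and we have the following properties.
\begin{enumerate}
\item[(P1)] All lengths are positive, and every site has degree one. In particular, a site is never an internal vertex of a shortest path.
\item[(P2)] For all $x,y$ there is a unique shortest path from $x$ to $y$. We denote it by $\pi(x,y)$.
\item[(P3)] For all distinct sites $u,w$ and every vertex $x$ we have $d(u,x)\ne d(w,x)$.
\end{enumerate}
For (P2), take two distinct shortest paths with the same endpoints and with as few arcs as possible. They are internally disjoint, so they form a simple cycle. Hence their sums of $a$ differ, a contradiction. For (P3), if $x\in\{u,w\}$ then exactly one of the two distances is zero. Otherwise their coefficients of $\eta^3$ are $u$ and $w$.

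We will repeatedly use two consequences of the triangle inequality.

\begin{observation}\label{obs:prefix}
If $d(u,v)<d(w,v)$, then $d(u,t)<d(w,t)$ for every vertex $t$ of $\pi(u,v)$.
\end{observation}
\begin{proof}
We have $d(u,t)+d(t,v)=d(u,v)<d(w,v)\le d(w,t)+d(t,v)$.
\end{proof}

\begin{observation}\label{obs:swap}
If a shortest path from $p$ to $q$ and a shortest path from $p'$ to $q'$ share a vertex, then $d(p,q')+d(p',q)\le d(p,q)+d(p',q')$.
\end{observation}
\begin{proof}
Exchange the suffixes of the two paths at the shared vertex.
\end{proof}

\section{Shortest Paths from a Distance Oracle}\label{sec:paths}

In this section we use Theorem~\ref{thm:oracle} to obtain random access to every shortest path of $G$. The idea is to read the name of a vertex of the path from a low-order term of the distance. We isolate one vertex by sampling, as in Seidel's method for finding witnesses of Boolean matrix products~\cite{Seidel}.

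\begin{lemma}\label{lem:select}
After randomized preprocessing in $n^{1+o(1)}$ time, given $s,t$ and $j$, we can find the vertex at position $j$ of $\pi(s,t)$ in $\tilde O(1)$ expected time. The answer is always correct.
\end{lemma}

\begin{proof}
We first build the oracle for $G$. The number $h(s,t)$ of arcs of $\pi(s,t)$ is the coefficient of $\eta$ in $d(s,t)$. A vertex $x$ is on $\pi(s,t)$ iff $d(s,x)+d(x,t)=d(s,t)$, and then its position is $h(s,x)$.

For every $1\le i\le\lceil\log_2 (2n)\rceil$ we draw $\lceil 96\ln n\rceil$ independent sets $Z$, each containing every vertex independently with probability $2^{-i}$. For each such $Z$ we build another oracle, after adding $\eta^4y$ to the length of every arc $xy$ with $y\in Z$. By (P2), this does not change the shortest paths. So the coefficient of $\eta^4$ in the distance from $s$ to $t$ is the sum of the vertices of $Z$ on $\pi(s,t)$ other than $s$. There are $O(\log^2n)$ oracles in total.

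Suppose that $h=h(s,t)\ge2$. Call a vertex of $\pi(s,t)$ \emph{central} if its position is in $[h/4,3h/4]$. There are at least $\lfloor h/2\rfloor\ge h/3$ central vertices. Let $i$ satisfy $2h\le2^i<4h$, and consider a set $Z$ drawn for this $i$. The probability that $Z$ contains exactly one of the $h$ vertices following $s$, and that this vertex is central, is at least
\[
\frac h3\cdot2^{-i}\cdot(1-2^{-i})^{h-1}\ \ge\ \frac1{12}\cdot\frac12 .
\]
By a union bound, with probability at least $1-n^{-2}$, for every pair $s,t$ with $h(s,t)\ge 2$ one of the $O(\log^2n)$ sums is a central vertex of $\pi(s,t)$.

A query with $h\le1$ is trivial. Otherwise, we test all the sums, find a central vertex $x$, and continue in whichever of $\pi(s,x)$ and $\pi(x,t)$ contains the desired position. This ends after $O(\log n)$ rounds. If in some round no sum is a central vertex, we answer the query using Dijkstra's algorithm. This happens with probability at most $n^{-2}$, so the expected time is $\tilde O(1)$.
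\end{proof}

The answers in Lemma~\ref{lem:select} do not depend on the random sets, so neither does the sequence of queries that we will make. We may therefore charge $\tilde O(1)$ time to each query.

By (P2), two shortest paths with the same first vertex intersect in a common prefix, and two shortest paths with the same last vertex intersect in a common suffix. Since we can test whether a vertex is on a given shortest path, binary search gives the following.

\begin{corollary}\label{cor:branch}
In $\tilde O(1)$ time we can find the last common vertex of $\pi(s,t)$ and $\pi(s,t')$, or the first common vertex of $\pi(s,t)$ and $\pi(s',t)$, together with its neighbors on the two paths.
\end{corollary}

\para{The order around a shortest path tree.}
Let $u$ be a site, and let $T$ be a subtree of its shortest path tree that contains $u$. An arc $xy$ \emph{leaves} $T$ if $x\in T$ and $y\notin T$. Associate with such an arc the path $\pi(u,x)$ followed by $xy$. For two distinct arcs that leave $T$, neither path is a prefix of the other. As $u$ has degree one, the two paths enter some vertex $t$ by the same edge and then diverge. We order the two arcs by the clockwise order in which their paths exit $t$, starting from the entering edge, and we denote this order by $\prec_u$.

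The outcome of a comparison does not depend on $T$, and by Corollary~\ref{cor:branch} it is computed in $\tilde O(1)$ time. The order $\prec_u$ is the one in which a clockwise tour around $T$ encounters the leaving arcs. Viewed cyclically, it is thus their clockwise order around the vertex obtained by contracting $T$.

\section{Gates and Conflicts}\label{sec:gates}

In this section we develop the three properties of gates that the algorithm needs. Every vertex has a gate that detects all the sites that improve on its current answer (Section~\ref{sec:find}), conflicts can be found quickly (Section~\ref{sec:search}), and there are few of them (Section~\ref{sec:count}).

\begin{definition}[Gate]
Let $u,u'$ be distinct sites. A \emph{$(u,u')$-gate} is an arc $xy$ such that
\[
d(u,x)<d(u',x)\qquad\text{and}\qquad d(u',y)<d(u,y).
\]
A site $w$ \emph{conflicts} with this gate if
\[
d(w,x)>d(u,x)\qquad\text{and}\qquad d(w,y)>d(u',y).
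\]
For a set $R$ of sites, the gate is \emph{$R$-free} if $u,u'\in R$ and no site of $R$ conflicts with it.
\end{definition}

The ordered pair $(u,u')$ is considered part of the gate, so there are at most $6n^3$ gates. Note that neither $u$ nor $u'$ conflicts with a $(u,u')$-gate.

\subsection{Finding a Gate}\label{sec:find}

\begin{lemma}\label{lem:gate}
Let $R$ be a set of at least two sites and let $v$ be a vertex. In $\tilde O(|R|)$ time we can find the site $u\in R$ that is farthest from $v$, and an $R$-free gate $g$, such that every site $w$ with $d(w,v)>d(u,v)$ conflicts with $g$.
\end{lemma}

\begin{proof}
The farthest site of $R$ from any given vertex is found with $|R|$ distance queries. In particular, we find $u$ this way. The site $u$ is the farthest from the last vertex of $\pi(u,v)$. It is not the farthest from the first vertex, since $d(u,u)=0$. Hence, by binary search we find an arc $xy$ of $\pi(u,v)$ such that $u$ is the farthest site of $R$ from $y$ but not from $x$.

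Among the sites $u'\in R$ with $d(u',x)>d(u,x)$, choose the one that maximizes $d(u',y)$. Since $u$ is the farthest from $y$, we have $d(u',y)<d(u,y)$, so $xy$ is a $(u,u')$-gate. It is $R$-free by the choice of $u'$. Finally, if $d(w,v)>d(u,v)$, then Observation~\ref{obs:prefix} gives $d(w,x)>d(u,x)$ and $d(w,y)>d(u,y)>d(u',y)$.
\end{proof}

\subsection{Searching Along a Bisector}\label{sec:search}

Fix two sites $u,u'$. Let $X=\{x: d(u,x)<d(u',x)\}$, and let $X'$ be the set of all other vertices. By (P3) and Observation~\ref{obs:prefix}, $X$ spans a subtree of the shortest path tree of $u$ that contains $u$, and the same holds for $X'$ and $u'$. The $(u,u')$-gates are exactly the arcs from $X$ to $X'$ (their duals form the \emph{bisector} of $u$ and $u'$). So the gates can be sorted by $\prec_u$, and their reversals can be sorted by $\prec_{u'}$.

\begin{lemma}\label{lem:interval}
Let $g_1\prec_u\dots\prec_u g_q$ be $(u,u')$-gates. For every site $w\notin\{u,u'\}$, the gates of this list that conflict with $w$ form a (possibly empty) cyclic interval. After $\tilde O(q)$ preprocessing time, the interval of any given $w$ can be found in $\tilde O(1)$ time.
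\end{lemma}

The rest of this subsection proves the lemma. We assume $q\ge2$, as a single gate can be tested directly. The preprocessing consists of sorting the reversed gates by $\prec_{u'}$.

Write $g_i=x_iy_i$. Let $\Gamma_i$ be the simple path from $u$ to $u'$ that consists of $\pi(u,x_i)$, the arc $g_i$, and the reversal of $\pi(u',y_i)$. Let $H$ be the union of all the $\Gamma_i$, viewed as an undirected plane graph. It consists of a tree $T$ inside $X$, a tree $T'$ inside $X'$, and $q$ edges between them. Contracting the two trees leaves $q$ parallel edges. The order $g_1,\dots,g_q$ is clockwise around $T$, and therefore counterclockwise around $T'$. Thus $H$ has $q$ faces $F_1,\dots,F_q$, where $F_i$ is to the right of $g_i$ and to the left of $g_{i+1}$, with indices taken modulo $q$.

\para{Locating the site.}
The site $w$ is a leaf, so the paths to it from $u$ and from $u'$ both pass through its only neighbor $\bar w$. Hence $w$ and $\bar w$ are either both in $X$ or both in $X'$, and $w$ is not an endpoint of a gate. Together with (P1), this shows that $w$ is not a vertex of $H$. So it lies inside one of the faces $F_i$.

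Suppose that $w\in X$. Then $T\cup\pi(u,\bar w)$ is a subtree of the shortest path tree of $u$ that lies inside $X$. All the gates leave this subtree, and so does the arc $\bar ww$. Contracting the subtree shows that $w\in F_i$ exactly when $\bar ww$ falls between $g_i$ and $g_{i+1}$ in the cyclic order given by $\prec_u$. We can therefore find the face of $w$ by binary search. If $w\in X'$, we do the same with $\prec_{u'}$ and the reversed gates. By (implicitly) shifting the indices, we assume from now on that $w\in F_q$.

\para{Choosing a direction.}
The next claim says that a gate that does not conflict with $w$ eliminates one side of the list.

\begin{claim}\label{claim:side}
Suppose that $w$ does not conflict with $g_i$. Then $w$ conflicts with no $g_j$ with $j<i$, or it conflicts with no $g_j$ with $j>i$. In $\tilde O(1)$ time we can name one of these two alternatives that holds.
\end{claim}

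\begin{proof}
Let $\alpha=d(w,x_i)-d(u,x_i)$ and $\beta=d(w,y_i)-d(u',y_i)$. Both are nonzero by (P3), and so $\min\{\alpha,\beta\}<0$.

Assume first that $\alpha\le\beta$, and let $P=\pi(w,x_i)$. We have $d(w,x_i)<d(u,x_i)<d(u',x_i)$, so Observation~\ref{obs:prefix} gives
\begin{equation}\label{eq:P}
d(w,p)<\min\{d(u,p),\,d(u',p)\}\qquad\text{for every vertex $p$ of $P$.}
\end{equation}
The path $P$ is disjoint from $\pi(u',y_i)$. Otherwise, Observation~\ref{obs:swap} would give $d(w,y_i)+d(u',x_i)\le d(w,x_i)+d(u',y_i)$, that is, $\beta\le d(w,x_i)-d(u',x_i)<\alpha$. It follows that the first vertex $t$ of $P$ that lies on $\Gamma_i$ is the first common vertex of $\pi(w,x_i)$ and $\pi(u,x_i)$. We find it using Corollary~\ref{cor:branch}.

If $\beta<\alpha$, we let $P=\pi(w,y_i)$ instead. By the symmetric argument, \eqref{eq:P} holds, and the first vertex $t$ of $P$ on $\Gamma_i$ is the first common vertex of $\pi(w,y_i)$ and $\pi(u',y_i)$. From here on the two cases are treated together.

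Observe that if $P$ meets $\Gamma_j$, then $w$ does not conflict with $g_j$. Indeed, in case of a conflict, Observation~\ref{obs:prefix} gives $d(u,p)<d(w,p)$ for all $p$ on $\pi(u,x_j)$, and $d(u',p)<d(w,p)$ for all $p$ on $\pi(u',y_j)$. By~\eqref{eq:P}, none of these vertices is on $P$.

We have $t\ne w$ because $w$ is not in $H$, and $t\notin\{u,u'\}$ by~\eqref{eq:P}. So $t$ is an internal vertex of $\Gamma_i$, and $P$ enters it by an edge $e$ that is not on $\Gamma_i$. The cyclic order around $t$ of $e$ and the two edges of $\Gamma_i$ tells us whether $e$ is on the left or on the right of $\Gamma_i$. We show that if it is on the left, then $P$ meets $\Gamma_j$ for every $j<i$.

Fix $j<i$. If $t$ is on $\Gamma_j$ we are done, so assume it is not. The paths $\Gamma_i$ and $\Gamma_j$ share a prefix and a suffix and are otherwise disjoint. Their middle parts form a simple cycle $C$, which we orient to agree with $\Gamma_i$. This cycle contains $t$ and both edges of $\Gamma_i$ at $t$, so the interior of $e$ lies strictly to the left of $C$. Contracting $T$ and $T'$ turns $C$ into the cycle formed by $g_i$ and $g_j$. Hence the faces of $H$ to the left of $C$ are $F_j,\dots,F_{i-1}$, and $w\in F_q$ lies strictly to the right of $C$. By the Jordan curve theorem, $P$ visits a vertex of $C$ before it reaches $t$. By the choice of $t$, this vertex is not on $\Gamma_i$, so it is on $\Gamma_j$.

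If $e$ is on the right of $\Gamma_i$, the same argument applies to every $j>i$. In this case the faces to the right of $C$ are $F_i,\dots,F_{j-1}$, and again $F_q$ is not one of them.
\end{proof}

By Claim~\ref{claim:side}, a gate that does not conflict with $w$ cannot lie between two gates that do. So the conflicting indices form an interval of $\{1,\dots,q\}$, which is a cyclic interval in the original indexing. A binary search guided by Claim~\ref{claim:side} either finds a conflicting gate or eliminates the whole list. If it finds one, two more binary searches, one on each side of it, find the ends of the interval. This proves Lemma~\ref{lem:interval}.

\subsection{Counting Conflicts}\label{sec:count}

We begin with two lemmas about an arbitrary strongly connected plane graph $\hat G$ with nonnegative lengths and distance function $\hat d$. Let $R$ be a set of its vertices. A \emph{far set} of $R$ is a set of the form
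\[
\{w\in R:\ \hat d(w,z)\ge\rho\},
\]
where $z$ is a vertex of $\hat G$ and $\rho$ is a real number. Far sets of sizes two and three are called \emph{far pairs} and \emph{far triples}.

\begin{lemma}\label{lem:pairs}
The far pairs of $R$ are the edges of a planar graph on $R$. In particular, there are at most $3|R|$ of them.
\end{lemma}

\begin{proof}
We may assume $|R|\ge5$. For every far pair $e$, fix $z_e$ and $\rho_e$ that define it. Take a tree of shortest paths into $z_e$, and let $T_e$ be the subtree formed by the paths that start in $R\setminus e$. Every vertex $t$ of $T_e$ satisfies $\hat d(t,z_e)<\rho_e$, so the two vertices of $e$ are not on $T_e$. The complement of a tree in the plane is open and connected. We can therefore draw $e$ as a simple curve $\gamma_e$ that avoids $T_e$, and in particular avoids $R\setminus e$. We choose these curves in general position, so that apart from common endpoints they meet only in finitely many proper crossings.

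Let $e$ and $f$ be disjoint far pairs. Let $P_f$ be the undirected path in $T_e$ between the two vertices of $f$, and let $P_e$ be the undirected path in $T_f$ between the two vertices of $e$. We claim that $P_e$ and $P_f$ are disjoint. A common vertex would lie on a shortest path from some $w\in f$ to $z_e$, and on a shortest path from some $u\in e$ to $z_f$. Observation~\ref{obs:swap} would then give the contradiction
\[
\rho_e+\rho_f\ \le\ \hat d(u,z_e)+\hat d(w,z_f)\ \le\ \hat d(w,z_e)+\hat d(u,z_f)\ <\ \rho_e+\rho_f .
\]

Now consider the closed curves $\gamma_e\cup P_e$ and $\gamma_f\cup P_f$. The curve $\gamma_e$ avoids $P_f\subseteq T_e$, the curve $\gamma_f$ avoids $P_e\subseteq T_f$, and $P_e$ avoids $P_f$. So the two closed curves meet exactly at the crossings of $\gamma_e$ and $\gamma_f$. Two closed curves in the plane (simple or not) that meet only in proper crossings do so an even number of times. The lemma follows from Theorem~\ref{thm:ht}.
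\end{proof}

\begin{lemma}\label{lem:triples}
The set $R$ has at most $276|R|$ far triples.
\end{lemma}

\begin{proof}
Let $J$ be the graph on $R$ in which two vertices are adjacent if some far triple contains both. Fix $A\subseteq R$, and let $A'$ contain each vertex of $A$ independently with probability $1/2$. Consider an edge $\{u,u'\}$ of $J[A]$ and a far triple $\{u,u',w\}$ that contains it. With probability at least $1/8$ we have $u,u'\in A'$ and $w\notin A'$, and then $\{u,u'\}$ is a far pair of $A'$. By Lemma~\ref{lem:pairs}, the expected number of far pairs of $A'$ is at most $3|A|/2$. Hence $J[A]$ has at most $12|A|$ edges.

Every nonempty induced subgraph of $J$ thus has a vertex of degree at most $24$. Deleting such vertices one at a time shows that $J$ has at most $\binom{24}{2}|R|=276|R|$ triangles. Every far triple is a triangle of $J$.
\end{proof}

To apply these lemmas to $G$, we represent every gate by a vertex.

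\begin{lemma}\label{lem:virtual}
There is a strongly connected plane graph $\hat G\supseteq G$ with nonnegative lengths such that the following holds for every set $R$ of sites and every $(u,u')$-gate $g$ with $u,u'\in R$. The set consisting of $u$, $u'$ and the sites of $R$ that conflict with $g$ is a far set of $R$ in $\hat G$.
\end{lemma}

\begin{proof}
Let $L$ be larger than all distances in $G$. Next to every edge of $G$, draw a parallel edge of length $L$ in both directions. For every $(u,u')$-gate $g=xy$, subdivide the new edge between $x$ and $y$ by a vertex $z_g$ at distance
\[
\theta=\bigl(L+d(u',y)-d(u,x)\bigr)/2\in(0,L)
\]
from $x$ along this edge. Gates that give the same point share a vertex. The distances between vertices of $G$ do not change. Setting $\rho=d(u,x)+\theta=d(u',y)+L-\theta$, we get for every site $w$
\[
\hat d(w,z_g)=\rho+\min\{d(w,x)-d(u,x),\ d(w,y)-d(u',y)\}.
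\]
For $w\in\{u,u'\}$ the minimum is zero, since $g$ is a gate. For any other site both terms are nonzero by (P3), so the minimum is nonnegative iff $w$ conflicts with $g$.
\end{proof}

The graph $\hat G$ is used only in the analysis. We can now bound the conflicts of a random sample.

\begin{lemma}\label{lem:sample}
Let $U$ be a set of $m$ sites, and let $R$ be a uniformly random subset of $U$ of size $r$, where $2\le r<m$. With probability at least $1/2$, both of the following hold.
\begin{enumerate}
\item[(i)] Every $R$-free gate conflicts with at most $k=\lceil 5m\ln n/r\rceil$ sites of $U$.
\item[(ii)] There are at most $2^{13}m$ triples $(u,u',w)$ such that $w\in U$ conflicts with some $R$-free $(u,u')$-gate.
\end{enumerate}
\end{lemma}

\begin{proof}
A fixed gate that conflicts with more than $k$ sites of $U$ is $R$-free with probability at most $e^{-kr/m}\le n^{-5}$. There are at most $6n^3$ gates, so (i) fails with probability at most $6/n^2\le1/4$.

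Let $N$ be the number of triples in (ii). All of them have $u,u'\in R$ and $w\notin R$. Choose $w$ uniformly from $U\setminus R$, and let $R^+=R\cup\{w\}$. If $w$ conflicts with an $R$-free $(u,u')$-gate, then $\{u,u',w\}$ is a far triple of $R^+$ by Lemma~\ref{lem:virtual}. Each far triple that contains $w$ arises from at most two ordered pairs $(u,u')$. Conditioned on $R^+$, the site $w$ is uniform in $R^+$. So by Lemma~\ref{lem:triples} it belongs to at most $3\cdot276$ far triples of $R^+$ in expectation. Therefore
\[
\mathbb E[N]\ \le\ 2\cdot3\cdot276\,(m-r)\ <\ 2^{11}m .
\]
By Markov's inequality, (ii) fails with probability at most $1/4$.
\end{proof}

\section{An $n^{1+o(1)}$ Algorithm}\label{sec:algorithm}

We now combine the lemmas of Section~\ref{sec:gates} to prove Theorem~\ref{thm:farthest}, and with it Theorem~\ref{thm:main}. Throughout the recursion, the graph $G$ and the data structure of Lemma~\ref{lem:select} stay the same, and so do the parameters
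\[
\tau=2^{\sqrt{\log_2n}}\qquad\text{and}\qquad r=\lceil30\,\tau\ln n\rceil .
\]

\para{The algorithm.}
The procedure $\textsc{Farthest}(U,Q)$ receives a nonempty set $U$ of sites and a set $Q$ of vertices. It returns, for every $v\in Q$, the site of $U$ that is farthest from $v$. The first call is made with all the sites and all the vertices of the input graph. Let $m=|U|$ and $k=\lceil5m\ln n/r\rceil$.
\begin{enumerate}
\item If $m\le r$, query all the distances from $U$ to $Q$ and return the answers.

\item Choose a uniformly random $R\subseteq U$ of size $r$. For every $v\in Q$, use Lemma~\ref{lem:gate} to find its farthest site $u_v\in R$ and an $R$-free gate $g_v$.

\item For every ordered pair $(u,u')$ of distinct sites of $R$, list the distinct $(u,u')$-gates found in step~2, sorted by $\prec_u$. For every nonempty list and every $w\in U\setminus R$, use Lemma~\ref{lem:interval} to find the gates of the list that conflict with $w$. Record them as at most two disjoint nonempty (non-cyclic) intervals labeled by $w$. Concatenate all the lists, and let $\mathcal I$ be the resulting family of labeled intervals.

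\item If some gate is in more than $k$ intervals, or if $|\mathcal I|>2^{14}m$, go back to step~2.

\item Scan the concatenated list and cut it into \emph{blocks}. The current block is closed after a gate as soon as at least $k$ intervals have their first gate in this block. The remaining gates, if any, form the last block. For every block $B$, let $U_B$ be the set of labels of the intervals that intersect $B$, and let $Q_B=\{v\in Q: g_v\in B\}$.

\item For every block $B$ with $U_B\ne\emptyset$, call $\textsc{Farthest}(U_B,Q_B)$. For every $v\in Q$, return the farther of $u_v$ and the site found for $v$ by the recursion, if there is one.
\end{enumerate}

\para{Running time.}
We first bound the time of a single call, excluding its recursive calls. Steps~1 and~2 take $\tilde O(r|Q|)$ time. In step~3 there are at most $r^2$ lists, of total length at most $|Q|$. So by Lemma~\ref{lem:interval} this step takes $\tilde O(|Q|+r^2m)$ time. The test in step~4 is a sweep over the interval endpoints and takes no longer. All the listed gates are $R$-free, so by Lemma~\ref{lem:sample} each attempt passes the test with probability at least $1/2$. The expected number of attempts is thus at most two.

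\begin{claim}\label{claim:blocks}
Every block $B$ has $|U_B|\le m/\tau$, and $\sum_B|U_B|\le2^{15}m$.
\end{claim}

\begin{proof}
Fewer than $k$ intervals start in $B$ before its last gate, and at most $k$ start at its last gate. An interval that intersects $B$ and starts in an earlier block contains the first gate of $B$, so there are at most $k$ such intervals. Since $m>r$ we have $k\le10m\ln n/r$, and hence $|U_B|\le3k\le m/\tau$.

For the sum, we count the pairs of a block and an interval that intersects it. In $|\mathcal I|$ of these pairs, the interval starts in the block. The first block is in no other pairs. Every other block is in at most $k$ other pairs, and we charge them to the at least $k$ intervals that start in the preceding block. So there are at most $2|\mathcal I|\le2^{15}m$ pairs.
\end{proof}

The same count shows that step~5 can be implemented by a sweep in $\tilde O(|Q|+m)$ time. A single call therefore takes $\tilde O(r|Q|+r^2|U|)$ expected time.

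By Claim~\ref{claim:blocks}, a call at depth $i$ has at most $n/\tau^i$ sites, so the depth of the recursion is at most $\log_\tau n=\sqrt{\log_2n}$. At depth $i$, the sets $Q$ are pairwise disjoint and the sets $U$ have total size at most $2^{15i}n$. The expected time of the entire recursion is thus
\[
\sum_{0\le i\le\sqrt{\log_2n}}\tilde O\bigl(rn+r^2\,2^{15i}\,n\bigr)\ =\ n\cdot2^{O(\sqrt{\log n})}.
\]
Adding the preprocessing of Sections~\ref{sec:prelim} and~\ref{sec:paths}, we get $n^{1+o(1)}$.

\para{Correctness.}
We use induction on $m$. Step~1 is clearly correct. Otherwise, fix $v\in Q$, let $w$ be the site of $U$ that is farthest from $v$, and let $B$ be the block that contains $g_v$. The candidates for $v$ in step~6 belong to $U$, so it suffices to show that $w$ is one of them.

If $w=u_v$ we are done. If not, then $d(w,v)>d(u_v,v)$, so $w\notin R$, and $w$ conflicts with $g_v$ by Lemma~\ref{lem:gate}. Hence $g_v$ lies in an interval labeled by $w$, and so $w\in U_B$. As $U_B\subseteq U$, the site $w$ is also the farthest site of $U_B$ from $v$. Since $|U_B|<m$, the recursive call returns it by induction. This holds for every outcome of the random choices, which therefore affect only the running time. The proof of Theorem~\ref{thm:farthest} is complete.

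\end{document}
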